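\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphatheorem}{\bf Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\Hom}{Hom}
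\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SSup}{SS}

\begin{document}

\title[Products of simple modules and rigid components]{Products of simple modules and rigid components of nilpotent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the simple module of a symmetric quiver Hecke algebra attached to a rigid component of Lusztig's nilpotent variety is real. The head and the socle of its product with an arbitrary simple module are given by generic extensions of modules over the preprojective algebra, and the product is simple exactly when the generic $\Ext^1$ vanishes. This proves, in every symmetric Kac-Moody type, one direction of the conjecture of Geiss-Leclerc-Schr\"oer and Lapid-M\'inguez on real modules, and the conjectures of Aizenbud-Lapid-M\'inguez on products with a rigid factor. We deduce an irreducibility criterion for induced modules of the affine $q$-web category, for $q$ generic or a root of unity, and of $p$-adic $GL_n$.
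\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Induction for $q$-web categories}

Let $\varepsilon\in\C^\times$, and let $2\le e\le\infty$ be the order of $\varepsilon^2$. Song and Wang \cite{SW26} identified the Grothendieck group of the affine $q$-web category at $q=\varepsilon$ with the dual of the Hall algebra of the cyclic quiver with $e$ vertices (the linear quiver if $e=\infty$). The simple modules $D_\bfm$ are indexed by multisegments and correspond to the dual canonical basis. This determines the decomposition matrices. The branching rules, and the multiplicative structure behind the identification, are among the problems posed in \cite[\S6.3]{SW26}.

Both lead to the induced modules $D_\bfm\circ D_\bfn$. When is such a module simple, and what is its head? By Frobenius reciprocity the second question asks for a branching rule. For Hecke algebras and a factor of rank one, the answer is the crystal graph, by work of Kleshchev, Grojnowski-Vazirani and Ariki. For larger factors both questions are hard already when $e=\infty$, where they concern parabolic induction for $p$-adic $GL_n$. We study them for the quiver Hecke algebra of an arbitrary quiver without loops, to which the web case will be reduced.

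\subsection{Works of \cite{GLS11, KKKO15, LM18, AL25}}

The simple modules $L_Z$ of a symmetric quiver Hecke algebra over $\C$ correspond to Lusztig's simple perverse sheaves $\cP_Z$ \cite{VV11}. Both are indexed by the irreducible components $Z$ of the varieties of nilpotent modules over the preprojective algebra $\Pi$ \cite{Lus91, KS97}. A simple module $L$ is \emph{real} if $L\circ L$ is simple. A component is \emph{rigid} if it contains a module $M$ with $\Ext^1_\Pi(M,M)=0$, or equivalently an open orbit. Leclerc \cite{Lec03} found simple modules that are not real, and Kashiwara and Saito \cite{KS97} found a component lying in the singular supports of two different sheaves $\cP_Z$.

Kang, Kashiwara, Kim and Oh \cite{KKKO15} proved that the product of a real simple module with any simple module has a simple head. Their theorem does not say which modules are real, or which module the head is. Two conjectures address these points.

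\begin{enumerate}
\item \emph{If $C$ is rigid, then $L_C$ is real.} This would follow from the open orbit conjecture of Geiss, Leclerc and Schr\"oer \cite[Conjecture 18.1]{GLS11}. Lapid and M\'inguez \cite{LM18} conjectured it in type $A$ together with its converse, and proved both for regular multisegments.
\item \emph{If $C$ is rigid, then the head of $L_C\circ L_Z$ is labelled by the generic extension of $Z$ by $C$, and $L_C\circ L_Z$ is simple if and only if the generic $\Ext^1$ vanishes.} This was conjectured in type $A$ in \cite{LM20, AL25, LM25}, and verified there for special families.
\end{enumerate}
For components reachable by cluster mutations from a standard seed, (1) follows from \cite{KKKO18, Qin17}. To our knowledge it is open whether every rigid component is reachable. Our arguments use no cluster structure.

\subsection{The main results}

Let $Q$ be a finite quiver without loops.

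\subsubsection{}
Our first result shows that the phenomena found by Leclerc and by Kashiwara-Saito never occur at a rigid component.

\begin{alphatheorem}[Theorems \ref{thm:unique} and \ref{thm:real}]\label{thm:A}
Let $C$ be a rigid component.
\begin{enumerate}
\item If the singular support of $\cP_Z$ contains $C$, then $Z=C$.
\item The simple module $L_C$ is real.
\end{enumerate}
\end{alphatheorem}

The proof doubles a rigid module $M\in C$. The module $M\oplus M$ is again rigid, so vanishing cycles there are concentrated in one degree. It is also fixed by $SL_2$. The Weyl group of $SL_2$ must then act by scalars, whereas after localization to the fixed points of the torus it interchanges the two copies of $M$. This leaves room for only one sheaf.

\subsubsection{}
Let $C$ be rigid and $Z$ arbitrary. Write $C*Z$ for the component whose generic module has a generic module of $C$ as a submodule, with quotient generic in $Z$. Define $Z*C$ by exchanging submodule and quotient. Let $\ext(C,Z)$ be the generic dimension of $\Ext^1_\Pi$ on $C\times Z$. Let $\dd$ be the invariant of \cite{KKKO18}, the order of vanishing of the composite of the two renormalized $R$-matrices.

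\begin{alphatheorem}[Theorem \ref{thm:head}]\label{thm:B}
Let $C$ be a rigid component and let $Z$ be any component.
\begin{enumerate}
\item The head of $L_C\circ L_Z$ is $L_{C*Z}$, and its socle is $L_{Z*C}$.
\item We have $\dd(L_C,L_Z)=\ext(C,Z)$. In particular $L_C\circ L_Z$ is simple if and only if $\ext(C,Z)=0$.
\end{enumerate}
\end{alphatheorem}

In the language of restriction, $L_C\boxtimes L_Z$ embeds in $\Res L_W$ if and only if $W=C*Z$. When $C$ is a simple $\Pi$-module this is the usual branching rule. Thus every rigid component defines an operator on the crystal, and the Kashiwara operators are the smallest examples.

\subsubsection{}
The canonical basis does not describe all simple modules in positive characteristic. It does describe the rigid ones, with no condition on the prime.

\begin{alphatheorem}[Theorem \ref{thm:modp}]\label{thm:C}
If $C$ is rigid, then $L_C$ remains simple on reduction modulo every prime.
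\end{alphatheorem}

\subsubsection{}
For a multisegment $\bfm$, possibly periodic, let $C_\bfm$ be the closure of the conormal bundle of its orbit.

\begin{alphatheorem}[Theorem \ref{thm:web}]\label{thm:D}
Let $2\le e\le\infty$, and suppose that $C_\bfm$ is rigid. Then the module $D_\bfm\circ D_\bfn$ of the affine $q$-web category is simple if and only if $\ext(C_\bfm,C_\bfn)=0$. In particular $D_\bfm$ is real.
\end{alphatheorem}

For affine Hecke algebras and for $p$-adic $GL_n$, Theorem \ref{thm:B} also gives the head and the socle; see Remark \ref{rem:padic}.

\subsubsection{}
The doubling argument is a geometric counterpart of the criterion of \cite{KKKO15} that a simple module is real when its $R$-matrix is a scalar. Fixed point localization of vanishing cycles was used by Cunningham and Ray \cite{CR23}, whose theorem gives Theorem \ref{thm:A}(1) for the components of Arthur type in type $A$. Fujita and Hernandez \cite{FH24} studied convolution products through hyperbolic restriction, and their use of a Fourier transform suggested the function $g$ of \S\ref{ssec:sheaf}. Hyperbolic restriction and characteristic cycles are also the subject of a recent preprint of Droschl \cite{Dro26}. We have not compared it in detail with the type $A$ case of our results, and there may be overlap.

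We do not prove that real modules have rigid components. Nor do we prove the open orbit conjecture in its original form, which concerns the semicanonical basis; Theorem \ref{thm:A}(1) is its analogue for singular supports.

\subsubsection{}
Section \ref{sec:prelim} collects the results that we quote. Theorem \ref{thm:A} is proved in Section \ref{sec:rigid}, and Theorem \ref{thm:B} in Section \ref{sec:heads}. Section \ref{sec:appl} contains Theorems \ref{thm:C} and \ref{thm:D} and some open problems.

\section{Nilpotent varieties and quiver Hecke algebras}\label{sec:prelim}

In this section we fix notation and state the known facts used later. Varieties are over $\C$, and sheaves have coefficients in $\C$.

\subsection{Nilpotent varieties}\label{ssec:nil}

Let $I$ be the vertex set of $Q$, and let $(\ ,\ )$ be the symmetrized Euler form on $\Z I$. For $\beta\in\N I$ fix an $I$-graded vector space $V$ of dimension $\beta$. Let $E_\beta$ be the space of representations of $Q$ on $V$, and let $G_\beta$ be the group of graded automorphisms of $V$. The trace pairing $\langle\ ,\ \rangle$ identifies $E_\beta^*$ with the space of representations of the opposite quiver.

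The nilpotent $\Pi$-module structures on $V$ form a closed Lagrangian subvariety
\[
\Lambda_\beta\subset T^*E_\beta=E_\beta\times E_\beta^*
\]
of pure dimension $\dim E_\beta$ \cite{Lus91}. Let $\bB_\beta$ be its set of irreducible components. By nilpotency, $\langle y,x\rangle=0$ for all $(x,y)\in\Lambda_\beta$.

Write $\hom$ and $\ext$ for the dimensions of $\Hom_\Pi$ and $\Ext^1_\Pi$, and also for their minimal values on a pair of components. For $M_1\in\Lambda_{\beta_1}$ and $M_2\in\Lambda_{\beta_2}$, Crawley-Boevey's formula \cite[Lemma 1]{CB00} reads
\begin{equation}\label{eq:CB}
\ext(M_1,M_2)=\hom(M_1,M_2)+\hom(M_2,M_1)-(\beta_1,\beta_2).
\end{equation}
It follows that the orbit of $M$ has codimension $\frac12\ext(M,M)$. So the orbit of a rigid module is dense in one component and meets no other; it is open in $\Lambda_\beta$.

Suppose that $V=V_1\oplus V_2$, with dimensions $\beta_1,\beta_2$. Then
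\[
E_\beta=E^0\oplus E^+\oplus E^-,\qquad E^0=E_{\beta_1}\times E_{\beta_2},
\]
where $E^+$ consists of the maps from $V_2$ to $V_1$, and $E^-$ of those from $V_1$ to $V_2$. Put $d_\pm=\dim E^\pm$ and $v=\dim\Hom_I(V_2,V_1)$, so that $(\beta_1,\beta_2)=2v-d_+-d_-$.

Consider the points of $\Lambda_\beta$ for which $V_1$ is a submodule equal to $M_1$, with quotient $M_2$. They form the vector space of cocycles $\cZ(M_2,M_1)$, which fits into an exact sequence
\[
0\to\Hom_\Pi(M_2,M_1)\to\Hom_I(V_2,V_1)\to\cZ(M_2,M_1)\to\Ext^1_\Pi(M_2,M_1)\to0 .
\]
By \eqref{eq:CB},
\begin{equation}\label{eq:cocycle}
\dim\cZ(M_2,M_1)=\hom(M_1,M_2)+d_++d_--v .
\end{equation}

\subsection{Perverse sheaves and hyperbolic restriction}

For a word $\bfi=(i_1,\dots,i_n)$ of weight $\beta$, consider the variety of pairs consisting of $x\in E_\beta$ and a flag of subrepresentations $0=V^0\subset\dots\subset V^n=V$ with $V^k/V^{k-1}$ simple at $i_k$. Let $\mathcal L_\bfi$ be the direct image on $E_\beta$ of its constant perverse sheaf. The simple perverse sheaves of which a shift is a summand of some $\mathcal L_\bfi$ are the \emph{Lusztig sheaves}. They are $G_\beta$-equivariant and self-dual, and their singular supports are unions of components of $\Lambda_\beta$ \cite{Lus91}.

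By \cite[Theorem 6.2.2]{KS97} and its proof (see also \cite{Hen24}), the Lusztig sheaves can be indexed as $\cP_Z$, $Z\in\bB_\beta$, so that for a suitable partial order on $\bB_\beta$,
\begin{equation}\label{eq:KS}
Z\subset\SSup(\cP_Z),\qquad\text{and}\qquad Z\subset\SSup(\cP_W)\ \Longrightarrow\ Z\le W .
\end{equation}

Let $T=\C^\times$. Decompose a representation of $T$ as $\mathbb E=\mathbb E^0\oplus\mathbb E^+\oplus\mathbb E^-$ by the signs of the weights. For a $T$-equivariant complex $\cK$ on $\mathbb E$, let $h^\pm\cK$ be the direct image with compact supports, under the projection to $\mathbb E^0$, of the restriction of $\cK$ to $\mathbb E^0\oplus\mathbb E^\pm$. Verdier duality exchanges $h^+$ and $h^-$ \cite{Bra03}.

Let $t\in T$ act by $t$ on $V_1$ and by $t^{-1}$ on $V_2$. The notation then agrees with \S\ref{ssec:nil}, and $h^\pm$ are Lusztig's restriction functors up to shift. By \cite{Lus91, Bra03}, there are finite-dimensional graded vector spaces $\sU^W_{Z_1,Z_2}$ such that
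\begin{equation}\label{eq:res}
h^-\cP_W\cong\bigoplus_{Z_1,Z_2}\sU^W_{Z_1,Z_2}\otimes(\cP_{Z_1}\boxtimes\cP_{Z_2})
\end{equation}
in the $G_{\beta_1}\times G_{\beta_2}$-equivariant derived category. The same formula holds for $h^+$ with the dual graded spaces.

\subsection{Convolution products}

Let $R_\beta$ be the quiver Hecke algebra of $Q$ over $\C$ \cite{KL09}, with the parameters for which it is the Ext-algebra of $\bigoplus_\bfi\mathcal L_\bfi$ \cite{VV11}. Let $L_Z$ be the self-dual graded simple module whose $\bfi$-weight space is the multiplicity space of $\cP_Z$ in $\mathcal L_\bfi$.The sheaves $\cP_Z$ correspond to the canonical basis and the modules $L_Z$ to its dual \cite{VV11}. Hence the graded multiplicity of $L_W$ in $L_{Z_1}\circ L_{Z_2}$ is the graded dimension of $\sU^W_{Z_1,Z_2}$. This holds up to a shift depending only on $\beta_1,\beta_2$, and up to a reversal of degrees depending only on conventions. We shall not distinguish a module from its grading shifts.

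\begin{proposition}\label{prop:known}
Let $Z_1,Z_2$ be components, and put $\sU=\bigoplus_W\s U^W_{Z_1,Z_2}$.
\begin{enumerate}
\item Some composition factor of $L_{Z_1}\circ L_{Z_2}$ has multiplicity one.
\item Suppose that $L_{Z_1}$ is real. Then $L_{Z_1}\circ L_{Z_2}$ has a simple head and a simple socle, each of multiplicity one. Exactly one $W$ contributes to the lowest degree of $\sU$, and $L_W$ is the head. Likewise the highest degree gives the socle. The difference of these two degrees is $\dd(L_{Z_1},L_{Z_2})$, and it is zero if and only if the product is simple.
\item If $L$ is real, then $L^{\circ n}$ is a real simple module, and $\dd(L^{\circ n},N)=n\,\dd(L,N)$ for $N$ simple. The maps $N\mapsto\hd(L\circ N)$ and $N\mapsto\soc(L\circ N)$ are injective on isomorphism classes of simple modules.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the additivity of extremal words \cite[\S2]{Kle14}. Parts (2) and (3) are in \cite[\S3]{KKKO15} and \cite[\S\S3.2, 4.1, 4.2]{KKKO18}, where degrees refer to the grading of the module.

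It remains to see which end of $\sU$ belongs to the head. This depends only on conventions, so one example decides it. Take simple $\Pi$-modules at adjacent vertices $i$ and $j$. The Lusztig sheaves are $\mathcal L_{ij}=\C_{E^+}[d_+]$ and $\mathcal L_{ji}=\C_{E^-}[d_-]$, and $h^-$ places them in degrees $-d_+$ and $d_-$. So the lowest degree belongs to the one-dimensional module with word $ij$, which is the head of $L(i)\circ L(j)$.
\end{proof}

\subsection{Vanishing cycles}

For a regular function $f$ on a smooth variety, let $\phi_f$ be the functor of vanishing cycles along $f^{-1}(0)$, normalized to preserve perversity. If $f$ is invariant under a group, $\phi_f$ is defined on the equivariant derived category. We use two further properties.

\begin{enumerate}
\item[(V1)] \cite{Mas04} If $\cP$ is perverse, then
\[
\supp\phi_f\cP=\{x\mid f(x)=0,\ (x,df_x)\in\SSup(\cP)\}.
\]
\item[(V2)] \cite{Ric19, Des22} If $f$ is a $T$-invariant function on a representation $\mathbb E$ of $T$, then $h^\pm\phi_f\cong\phi_{f|\mathbb E^0}\,h^\pm$ on $T$-equivariant complexes.
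\end{enumerate}

For $y\in E_\beta^*$, let $G_y$ be its stabilizer, let $\phi_y$ be the vanishing cycles of the linear function $\langle y,\cdot\rangle$, and put
\[
\Lambda^y=\{x\in E_\beta\mid(x,y)\in\Lambda_\beta\}.
\]
For a Lusztig sheaf $\cP$, the perverse sheaf $\phi_y\cP$ is $G_y$-equivariant. By (V1), its support is
\begin{equation}\label{eq:supp}
\supp\phi_y\cP=\{x\mid(x,y)\in\SSup(\cP)\}\subset\Lambda^y .
\end{equation}
All of this applies to $\cP_{Z_1}\boxtimes\cP_{Z_2}$, which is a Lusztig sheaf of the quiver $Q\sqcup Q$, with singular support $\SSup(\cP_{Z_1})\times\SSup(\cP_{Z_2})$.

\section{Rigid components and real simple modules}\label{sec:rigid}

In this section we prove Theorem \ref{thm:A}.

\subsection{Two lemmas}

\begin{lemma}\label{lem:stalk}
Let $M=(x,y)\in\Lambda_\beta$ be rigid, and let $\cP$ be a Lusztig sheaf on $E_\beta$. The stalk $(\phi_y\cP)_x$ is concentrated in the degree $-\dim G_yx$, which does not depend on $\cP$. It is nonzero if and only if $M\in\SSup(\cP)$.
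\end{lemma}

\begin{proof}
The orbit of $M$ is open in $\Lambda_\beta$, so $G_yx$ is open in $\Lambda^y$. The restriction of $\phi_y\cP$ to $G_yx$ is therefore an equivariant perverse sheaf on a single orbit, that is, a local system in degree $-\dim G_yx$. The last assertion follows from \eqref{eq:supp}.
\end{proof}

\begin{lemma}\label{lem:sum}
Suppose that $\sU^W_{Z_1,Z_2}\ne0$, and let $M_a\in\SSup(\cP_{Z_a})$ for $a=1,2$. Then $M_1\oplus M_2\in\SSup(\cP_W)$.
\end{lemma}

\begin{proof}
Write $M_1\oplus M_2=(x,y)$. Both $x$ and $y$ are fixed by $T$. By \eqref{eq:res}, \eqref{eq:supp} and (V2), the point $x$ lies in the support of $\phi_y h^-\cP_W\cong h^-\phi_y\cP_W$. The support of $\phi_y\cP_W$ is closed and $T$-stable, so it contains the support of $h^-\phi_y\cP_W$. Now apply \eqref{eq:supp} to $\cP_W$.
\end{proof}

\subsection{The doubling argument}

\begin{theorem}\label{thm:unique}
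Let $C$ be a rigid component. If $C\subset\SSup(\cP_Z)$, then $Z=C$.
\end{theorem}

\begin{proof}
Let $M=(x,y)\in C$ be a rigid module on $V$. Realize the rigid module $M\oplus M$ on $V\otimes\C^2$, as $(\mathbf x,\mathbf y)=(x\otimes1,y\otimes1)$. The subgroup $SL_2\subset G_{2\beta}$ fixes $\mathbf x$ and $\mathbf y$, and $T$ is its diagonal torus. Let $w\in SL_2$ represent the nontrivial element of the Weyl group. It acts on the fixed locus $E^0=E_\beta\times E_\beta$ of $T$ by interchanging the factors. It acts on $H^*_T(\mathrm{pt})=\C[z]$ by $z\mapsto-z$.

For a $T$-equivariant complex $\cK$ on $E_{2\beta}$, put
\[
\Gamma(\cK)=H_T^*\big((\phi_{\mathbf y}\cK)_{\mathbf x}\big)[z^{-1}].
\]
A complex on $E^0$ is regarded as a complex on $E_{2\beta}$ by direct image. The functor $\Gamma$ is $\C[z]$-linear, so it factors through the $T$-equivariant derived category with $z$ inverted. If $\cK$ is equivariant under the normalizer of $T$, then $w$ acts on $\Gamma(\cK)$ and preserves degrees.

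Since $L_Z\circ L_C\ne0$, there is a $W\in\bB_{2\beta}$ with $\sU^W_{Z,C}\neq0$. We compute the action of $w$ on $\Gamma(\cP_W)$ in two ways.

\smallskip
\emph{Step 1: $w$ is a scalar in each degree.}
The stalk $(\phi_{\mathbf y}\cP_W)_{\mathbf x}$ is an $SL_2$-equivariant complex on a point. By Lemma \ref{lem:stalk} applied to $M\oplus M$, it has cohomology in only one degree. As $SL_2$ is connected, it is a shift of a vector space $U$ with trivial equivariant structure. So $\Gamma(\cP_W)$ is a shift of $U\otimes\C[z^{\pm1}]$, and $w$ acts on $Uz^k$ by $(-1)^k$.

\smallskip
\emph{Step 2: localization.}
Let $\cK$ be the restriction of $\cP_W$ to $E^0$. There are natural maps
\[
\cP_W\longrightarrow\cK\longleftarrow h^-\cP_W .
\]
Their cones are obtained from complexes on the complement of $E^0$ in $E_{2\beta}$ and in $E^0\oplus E^-$, respectively. There $T$ has finite stabilizers, so both cones are killed by a power of $z$. Thus both maps become isomorphisms once $z$ is inverted. The first map is equivariant under the normalizer of $T$.

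For a pair $a=(Z_1,Z_2)$, write $\bar a=(Z_2,Z_1)$ and $\cP_a=\cP_{Z_1}\boxtimes\cP_{Z_2}$. By \eqref{eq:res}, with $z$ inverted we have
\begin{equation}\label{eq:loc}
\cK\cong\bigoplus_a\sU^W_a\otimes\cP_a,\qquad
\Gamma(\cP_W)\cong\Gamma(\cK)\cong\bigoplus_a\Gamma_a,
\end{equation}
where $\Gamma_a=\sU_a^W\otimes\Gamma(\cP_a)$.

\smallskip
\emph{Step 3: $w$ maps $\Gamma_a$ into $\Gamma_{\bar a}$.}
The connected group $T$ acts trivially on $E^0$, and $\cP_a$ is perverse. So the equivariant structure of $\cP_a$ is trivial, and
\[
\Gamma(\cP_a)=(\phi_{(y,y)}\cP_a)_{(x,x)}\otimes\C[z^{\pm1}],\qquad
\Hom^*_T(\cP_a,\cP_b)=\Ext^*(\cP_a,\cP_b)\otimes\C[z].
\]
By Lemma \ref{lem:stalk} for the rigid module $(M,M)$ of $Q\sqcup Q$, the stalks $(\phi_{(y,y)}\cP_a)_{(x,x)}$ lie in one and the same degree for all $a$. If $a\ne b$, then $\Ext^*(\cP_a,\cP_b)$ lies in positive degrees, so it acts by zero on these stalks. Hence $\Gamma$ kills every morphism from a shift of $\cP_a$ to a shift of $\cP_b$ when $a\neq b$, also after $z$ is inverted.

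The action of $w$ is the composite of the canonical map $\Gamma(\cK)\to\Gamma(w^*\cK)$ with the map induced by the isomorphism $w^*\cK\to\cK$. We have $w^*\cP_a\cong\cP_{\bar a}$. Under \eqref{eq:loc}, this isomorphism is therefore a matrix of morphisms $\sU^W_a\otimes\cP_{\bar a}\to\sU_b^W\otimes\cP_b$. Only the entries with $b=\bar a$ survive under $\Gamma$, which proves the claim.

\smallskip
Now take $a=(Z,C)$. The module $M$ lies in $\SSup(\cP_Z)$ by hypothesis and in $\SSup(\cP_C)$ by \eqref{eq:KS}. So $\Gamma_a\ne0$ by Lemma \ref{lem:stalk}. The subspace $\Gamma_a$ is graded, so $w\Gamma_a=\Gamma_a$ by Step 1, while $w\Gamma_a\subset\Gamma_{\bar a}$ by Step 3. Therefore $a=\bar a$, that is, $Z=C$.
\end{proof}

\subsection{Reality}

If $M\in C$ is rigid, we write $C^n$ for the rigid component containing $M^{\oplus n}$.

\begin{theorem}\label{thm:real}
Let $M_1\oplus M_2$ be rigid. Let $C_1$, $C_2$ and $C_{12}$ be the components containing $M_1$, $M_2$ and $M_1\oplus M_2$. Then $L_{C_1}\circ L_{C_2}\cong L_{C_{12}}$. In particular, for $C$ rigid, $L_C$ is real and $L_C^{\circ n}\cong L_{C^n}$.
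\end{theorem}

\begin{proof}
Let $L_W$ be a composition factor of $L_{C_1}\circ L_{C_2}$. By \eqref{eq:KS} and Lemma \ref{lem:sum}, $\SSup(\cP_W)$ contains $M_1\oplus M_2$, and hence $C_{12}$. By Theorem \ref{thm:unique}, $W=C_{12}$. So all composition factors are isomorphic, and by Proposition \ref{prop:known}(1) there is only one.
\end{proof}

\section{Heads and socles via generic extensions}\label{sec:heads}

In this section we prove Theorem \ref{thm:B}. We fix a rigid component $C$ and a rigid module $M\in C$. We first treat the powers $L_C^{\circ n}$ for large $n$, where the degenerate extensions have codimension at least two. We then descend to $n=1$.

\subsection{Generic extensions}

For a component $Z$, choose a nonempty $G_\beta$-stable open subset $Z^\circ\subset Z$ which meets no other component, and on which $\hom(M,N)$ and $\hom(N,M)$ are minimal. Let $C*Z$ be the closure of the set of modules having a submodule isomorphic to $M$ with quotient in $Z^\circ$. It does not change when $Z^\circ$ is shrunk. Define $Z*C$ by exchanging submodule and quotient.

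The next lemma is due to Aizenbud and Lapid \cite{AL25}. We include its short proof.

\begin{lemma}\label{lem:star}
The set $C*Z$ is a component, the map $Z\mapsto C*Z$ is injective, and $C*(C^n*Z)=C^{n+1}*Z$. The same holds on the other side.
\end{lemma}

\begin{proof}
Consider the pairs consisting of a nilpotent module and a submodule isomorphic to $M$ with quotient $N\in Z^\circ$. They form an irreducible variety. By \eqref{eq:cocycle} its dimension is
\[
v+\dim E^0+\dim\cZ(N,M)=\dim E^0+d_++d_-+\hom(M,N).
\]
Forgetting the submodule maps it to the nilpotent variety, which has dimension $\dim E^0+d_++d_-$. The tangent spaces of the fibres embed in $\Hom_\Pi(M,N)$. So the image has full dimension, and $C*Z$ is a component.

Suppose that $C*Z=C*Z'$, and let $N'$ be a generic point of it. The injections $M\to N'$ form an irreducible variety. Those with cokernel in $Z^\circ$ form a nonempty open subset, and so do those with cokernel in $Z'^\circ$. Thus $Z^\circ$ meets $Z'^\circ$, and $Z=Z'$.

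A generic point of $C*(C^n*Z)$ has a filtration with successive quotients $M$, $M^{\oplus n}$ and a module in $Z^\circ$. The first two form a submodule $M^{\oplus(n+1)}$, since $M$ is rigid. This gives an inclusion of components, hence an equality. The other side follows by duality.
\end{proof}

\subsection{A perverse sheaf on the space of extensions}\label{ssec:sheaf}

Fix a component $Z$ and an integer $n>\ext(C,Z)$. Let $V_1$ and $V_2$ be the graded spaces underlying $C^n$ and $Z$, and let $d_\pm$ and $v$ be as in \S\ref{ssec:nil}. Put
\[
k_-=v-d_+-n\hom(C,Z),\qquad k_+=d_--v+n\hom(Z,C),
\]
and let $\mathcal N(Z)$ be the set of components $Y$ with $Z\subset\SSup(\cP_Y)$.

\begin{proposition}\label{prop:degree}
For all $W$ and all $Y\in\mathcal N(Z)$, the space $\sU^W_{C^n,Y}$ lies in degrees between $k_-$ and $k_+$. For $W=C^n*Z$, the degree $k_-$ is attained for some $Y\in\mathcal N(Z)$. For $W=Z*C^n$, the degree $k_+$ is attained for some $Y\in\mathcal N(Z)$.
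\end{proposition}

\begin{proof}
\emph{Step 1: the base.}
Write $M^{\oplus n}=(x_1,y_1)$, choose a point $(x_2,y_2)\in Z^\circ$, and put $y_0=y_1\oplus y_2$. The orbit $B_1=G_{y_1}x_1$ is open in $\Lambda^{y_1}$. Let $B_2$ be a nonempty smooth irreducible open subset of $\Lambda^{y_2}$ with $B_2\times\{y_2\}\subset Z^\circ$, and put $B=B_1\times B_2\subset E^0$.

The perverse sheaves $\phi_{y_0}(\cP_{Z_1}\boxtimes\cP_{Z_2})$ are $G_{y_1}$-equivariant and finite in number. After shrinking $B_2$, each of them restricts on $B$ to a local system in degree $-\dim B$. By \eqref{eq:supp} and Theorem \ref{thm:unique}, this local system is nonzero exactly when $Z_1=C^n$ and $Z_2\in\mathcal N(Z)$.

\smallskip
\emph{Step 2: the sheaf.}
Let $E=E^0\oplus E^+\oplus E^-$ be the space of representations on $V_1\oplus V_2$, and let $H=(E^-)^*\subset E^*$. The elements of $H$ are maps from $V_2$ to $V_1$, so $T$ acts on $H$ with positive weight. On $E\times H$ consider the $T$-invariant function and the perverse sheaf
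\[
g(x,\eta)=\langle y_0+\eta,x\rangle,\qquad
\cG=\phi_g\big(\cP_W\boxtimes\C_H[d_-]\big).
\]
The differential of $g$ is $y_0+\eta$ in the direction of $E$. In the direction of $H$ it is the component $x_-\in E^-$ of $x$. By (V1),
\begin{equation}\label{eq:suppG}
\supp\cG=\{(x,\eta)\mid x_-=0,\ (x,y_0+\eta)\in\SSup(\cP_W)\}.
\end{equation}
So $\cG$ is supported on $\Pi$-modules having $V_1$ as a submodule. Let $\cZ$ be the set of all such modules $(x,y_0+\eta)$ whose diagonal part lies over $B$. It is a vector bundle over $B$ whose fibres are spaces of cocycles. By \eqref{eq:cocycle} its rank is $d_--k_-$. The restriction of $\cG$ to $\cZ$ is perverse, since $\cZ$ is open in a closed set containing the support.

The support of $\cG$ meets the repelling locus $(E^0\oplus E^-)\times\{0\}$ only in $E^0$. So (V2) and \eqref{eq:res} give
\[
\cG|_{E^0}\cong h^-\cG\cong\phi_{y_0}(h^-\cP_W)[d_-]
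\cong\bigoplus_{Z_1,Z_2}\sU^W_{Z_1,Z_2}[d_-]\otimes\phi_{y_0}(\cP_{Z_1}\boxtimes\cP_{Z_2}).
\]
Restrict to the zero section $B\subset\cZ$ and use Step 1. We find that, for every $k$,
\begin{equation}\label{eq:degree}
\cH^{\,k-k_--\dim\cZ}(\cG)|_B\ne0
\iff
\bigoplus_{Y\in\mathcal N(Z)}\sU^W_{C^n,Y}\text{ is nonzero in degree }k.
\end{equation}
A perverse sheaf on $\cZ$ has no cohomology below degree $-\dim\cZ$. This proves the lower bound $k_-$.

\smallskip
\emph{Step 3: the bound is attained.}
Let $W=C^n*Z$. Every module in $\cZ$ lies in $W\subset\SSup(\cP_W)$, so by \eqref{eq:suppG} the support of $\cG$ contains $\cZ$. Let $\cZ'$ be the largest open subset of $\cZ$ on which $\cG$ is a local system in degree $-\dim\cZ$. It is dense, and this local system is nonzero. We claim that, after shrinking $B_2$, the complement of $\cZ'$ has codimension at least two.

The group $G_{y_1}$ and the unipotent group $U=1+\Hom_I(V_2,V_1)$ act by conjugation on $E\times(y_0+H)$ and preserve $g$. The sheaf $\cG$ is equivariant, so they preserve $\cZ'$. Since $G_{y_1}$ is transitive on $B_1$, it suffices to work over $\{x_1\}\times B_2$.

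Over a point of $B_2$, with corresponding module $N$, the $U$-orbits in the fibre of $\cZ$ are the elements of
\[
\Ext^1_\Pi(N,M^{\oplus n})=\C^n\otimes\Ext^1_\Pi(N,M).
\]
The second factor has dimension $r=\ext(C,Z)<n$. The tensors of rank $r$ form a single orbit of the group $GL_n\subset\operatorname{Aut}(M^{\oplus n})\subset G_{y_1}$. Their complement is empty if $r=0$, and has codimension $n-r+1\geq2$ otherwise. Hence $GL_n\ltimes U$ has, in each fibre, an open orbit whose complement has codimension at least two. The set $\cZ'$ meets these orbits over a nonempty open subset of $B_2$, and there it contains them. This proves the claim.

Let $j:\cZ'\to\cZ$ be the inclusion and $i$ the inclusion of the complement. Since $\cG$ is perverse, $i^!\cG$ has no cohomology in degrees below $-\dim\cZ+2$. Therefore
\[
\cH^{-\dim\cZ}(\cG)\cong j_*\cH^{-\dim\cZ}(j^*\cG),
\]
where $j_*$ is the underived direct image. A local system on a smooth variety extends across a subset of codimension two. So the right side is a nonzero local system on all of $\cZ$, and in particular it is nonzero along $B$. By \eqref{eq:degree}, the degree $k_-$ is attained.

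\smallskip
\emph{Step 4: the upper bound.}
Repeat the argument with $E^+$ and $E^-$ exchanged, so that $V_2$ is the submodule and $h^+$ replaces $h^-$. The multiplicity spaces of $h^+$ then lie in degrees at least $v-d_--n\hom(Z,C)=-k_+$, and this degree is attained for $W=Z*C^n$. These spaces are dual to those of $h^-$, which gives the assertions about $k_+$.
\end{proof}

\subsection{Identification of the head}

\begin{theorem}\label{thm:head}
For $C$ rigid and $Z$ arbitrary,
\[
\hd(L_C\circ L_Z)\cong L_{C*Z},\qquad\soc(L_C\circ L_Z)\cong L_{Z*C},\qquad\dd(L_C,L_Z)=\ext(C,Z).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:real} and Proposition \ref{prop:known}, the rule $L_{\theta(Z)}=\hd(L_C\circ L_Z)$ defines an injective map $\theta$ on components. The module $L_{C^n}\circ L_Z=L_C^{\circ n}\circ L_Z$ has a simple head and maps onto $L_{\theta^n(Z)}$. So its head is $L_{\theta^n(Z)}$. Put $\tau(Z)=C*Z$. By Lemma \ref{lem:star}, $\tau$ is injective and $\tau^n(Z)=C^n*Z$.

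Fix $\beta$, and let $n>\ext(C,Z)$ for all $Z\in\bB_\beta$. By Proposition \ref{prop:degree}, for each $Z\in\bB_\beta$ there is a $Y\in\mathcal N(Z)$ such that $W=\tau^n(Z)$ contributes to the lowest degree of $\bigoplus_W\sU^W_{C^n,Y}$, and this degree is $k_-$. Proposition \ref{prop:known}(2) then gives
\begin{equation}\label{eq:match}
\theta^n(Y)=\tau^n(Z).
\end{equation}
Since $\theta$ is injective, $Y$ is determined by $Z$. Since $\tau$ is injective, $Z\mapsto Y$ is a permutation of the finite set $\bB_\beta$. It satisfies $Z\le Y$ by \eqref{eq:KS}, so it is the identity. Thus $\theta^n=\tau^n$ on $\bB_\beta$ for all large $n$.

Now let $Z$ be given, and take $n$ large for the dimension vectors of both $Z$ and $\tau(Z)$. Then
\[
\theta^n(\theta Z)=\theta^{n+1}(Z)=\tau^{n+1}(Z)=\tau^n(\tau Z)=\theta^n(\tau Z),
\]
and so $\theta Z=\tau Z$. This identifies the head. The socle is identified in the same way, using $k_+$.

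Finally, we have seen that $Y=Z$ in \eqref{eq:match}, and likewise for the socle. So for large $n$ the extreme degrees of $\bigoplus_W\sU^W_{C^n,Z}$ are exactly $k_-$ and $k_+$. By Proposition \ref{prop:known} and \eqref{eq:CB},
\begin{align*}
n\,\dd(L_C,L_Z)&=k_+-k_-\\
&=n\hom(C,Z)+n\hom(Z,C)+d_++d_--2v=n\ext(C,Z).\qedhere
\end{align*}
\end{proof}

\section{Applications}\label{sec:appl}

In this section we pass to positive characteristic and to the affine $q$-web category.

\subsection{Reduction modulo $p$}

The algebra $R_\beta$ is defined over $\Z$, and its simple graded modules are defined over $\Q$ \cite{KL09}. Each of them therefore has a graded $R_\beta(\Z)$-lattice. Theorem \ref{thm:C} follows from Theorem \ref{thm:real} and the next result, whose proof adapts an argument of \cite{KKKO15}.

\begin{theorem}\label{thm:modp}
Let $L$ be a lattice in a real simple module. Then $\bar L=L/pL$ is simple for every prime $p$.
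\end{theorem}

\begin{proof}
For a module $N$, let $N_z$ be $N[z]$ with $z$ added to the action of each polynomial generator of $R_\beta$. By \cite[\S1.3]{KKK18} there are homomorphisms
\[
\rho:N_z\circ N'\to N'\circ N_z,\qquad\rho':N'\circ N_z\to N_z\circ N',
\]
defined over $\Z$ and natural in $N$ and $N'$. The composite $\rho'\rho$ is induced by a homogeneous polynomial in $z$ whose leading coefficient is $\pm1$ and whose other coefficients are central of positive degree. Such central elements kill $L\boxtimes L$. So for $N=N'=L$ we have $\rho'\rho=\pm z^k$ for some $k$.

Write $\rho=z^sr$ and $\rho'=z^{s'}r'$ with $s$ and $s'$ maximal. The maps $r$ and $r'$ are defined over $\Z$. At $z=0$ they are nonzero endomorphisms of the lattice $L\circ L$ in an absolutely simple module, hence nonzero integers $c$ and $c'$. Since $r'r=\pm z^{k-s-s'}$, we get $cc'=\pm1$.

Let $N\subset\bar L$ be a submodule. By naturality, the reduction of $\rho$ maps $N_z\circ\bar L$ into $\bar L\circ N_z$. The quotient of $\bar L\circ\bar L_z$ by $\bar L\circ N_z$ has no $z$-torsion, so the same holds for the reduction of $r$. Setting $z=0$ gives $N\circ\bar L\subset\bar L\circ N$. The projection $\bar L\circ\bar L\to\bar L\circ(\bar L/N)$ kills the right side and maps the left side onto $N\circ(\bar L/N)$. Hence $N=0$ or $N=\bar L$.
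\end{proof}

\subsection{The affine $q$-web category}

Let $Q_e$ be the cyclic quiver with $e$ vertices, or the linear quiver if $e=\infty$. For a multisegment $\bfm$, let $x_\bfm$ be the corresponding nilpotent representation, and let $\mathrm{IC}_\bfm$ be the intersection complex of its orbit closure. For a complex $\cK$, let $s(\cK,x)$ be the total dimension of its stalk cohomology at $x$.

By \cite[Theorems B and C]{SW26}, the standard modules $\Delta_\bfm$ of the affine $q$-web category are induced from segments. Their classes form a basis of the Grothendieck group, and
\begin{equation}\label{eq:SW}
[\Delta_\bfm\circ\Delta_\bfn]=[\Delta_{\bfm+\bfn}],\qquad[\Delta_\bfm:D_\bfk]=s(\mathrm{IC}_\bfk,x_\bfm).
\end{equation}
The points of $C_\bfm$ are $\Pi$-modules, which need not be nilpotent if $\bfm$ is periodic. Rigidity, $\ext$ and generic extensions are defined for them as before.

\begin{theorem}\label{thm:web}
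Suppose that $C_\bfm$ is rigid. If $\ext(C_\bfm,C_\bfn)=0$, then $D_\bfm\circ D_\bfn\cong D_{\bfm+\bfn}$. Otherwise $C_\bfm*C_\bfn$ and $C_\bfn*C_\bfm$ label two distinct composition factors of $D_\bfm\circ D_\bfn$, each of multiplicity one.
\end{theorem}

\begin{proof}
If $e=\infty$, let $Q$ be a large finite part of $Q_e$ and put $\bfm^+=\bfm$. If $e<\infty$, let $Q=Q_{e+1}$ be obtained by replacing the vertex $0$ with an arrow $0\to0'$. Let $\bfm^+$ be the multisegment of the representation obtained from $x_\bfm$ by placing the identity map on the new arrow.

The representations of $Q$ with the new arrow invertible form an open substack isomorphic to the stack of representations of $Q_e$. Hence
\[
s(\mathrm{IC}_\bfk,x_\bfm)=s(\mathrm{IC}_{\bfk^+},x_{\bfm^+}).
\]
Similarly, the modules over the preprojective algebra of $Q$ with the new arrow invertible form a full subcategory closed under extensions. It is equivalent to the category of $\Pi$-modules for $Q_e$, and $C_\bfm$ corresponds to $C_{\bfm^+}$. So rigidity, $\ext$ and generic extensions are the same for $\bfm,\bfn$ as for $\bfm^+,\bfn^+$.

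The Lusztig sheaves of $Q$ are the complexes $\mathrm{IC}_{\mathbf a}$ with $\mathbf a$ aperiodic, and the components of the nilpotent varieties are the corresponding $C_{\mathbf a}$ \cite{Lus91, Lus92}. By \eqref{eq:KS}, $\mathrm{IC}_{\mathbf a}=\cP_{C_{\mathbf a}}$. For $e<\infty$, no segment of $\bfm^+$ ends at $0$, so $\bfm^+$ is aperiodic.

The stalks of these complexes lie in degrees of one parity. So the $T$-equivariant cohomology of the stalk at a fixed point $x_1\oplus x_2$ is free over $\C[z]$. Localizing as in Step 2 of the proof of Theorem \ref{thm:unique} gives
\begin{equation}\label{eq:stalks}
s(\cP_W,x_1\oplus x_2)=\sum_{Z_1,Z_2}\dim\sU^W_{Z_1,Z_2}\;s(\cP_{Z_1},x_1)\,s(\cP_{Z_2},x_2).
\end{equation}
Take $x_1$ and $x_2$ with the new arrow invertible. Only components of the form $C_{\bfm^+}$ then contribute to the right side. If $W$ is not of this form, the left side vanishes, so $L_W$ does not occur in $L_{C_{\bfm^+}}\circ L_{C_{\bfn^+}}$. If $W=C_{\bfk^+}$, compare \eqref{eq:stalks} with \eqref{eq:SW}. As the decomposition matrix is invertible, we obtain
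\[
[D_\bfm\circ D_\bfn:D_\bfk]=[L_{C_{\bfm^+}}\circ L_{C_{\bfn^+}}:L_{C_{\bfk^+}}].
\]
The theorem now follows from Theorem \ref{thm:head} and Proposition \ref{prop:known}(2). Note that when $\ext$ vanishes, the generic extension is a direct sum, with multisegment $\bfm+\bfn$.
\end{proof}

\begin{rem}\label{rem:padic}
The thin strand part of the affine $q$-web category consists of the affine Hecke algebras of type $A$. Their finite-dimensional integral modules are the nilpotent modules over the quiver Hecke algebras of $Q_e$, compatibly with induction \cite{BK09, Rou08}. So Theorem \ref{thm:B} describes heads and socles of induced modules over these algebras, at roots of unity as well as for generic $q$.

For $e=\infty$ this gives the following for $GL_n$ over a non-archimedean local field, with $Z(\bfm)$ Zelevinsky's irreducible representation. Suppose that $C_\bfm$ has an open orbit. Then $Z(\bfm)\times Z(\bfm)$ is irreducible. For any $\bfn$, the socle and the cosocle of $Z(\bfm)\times Z(\bfn)$ are irreducible and are labelled by the two generic extensions. This representation is irreducible if and only if $\ext(C_\bfm,C_\bfn)=0$.
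\end{rem}

\subsection{Some open problems}

\begin{enumerate}
\item Decide whether every real simple module has a rigid component.
\item Show that $[L_C]$ is the dual semicanonical basis vector of $C$ when $C$ is rigid.
\item Determine the socle of the thick restriction functors of \cite{SW26} on all simple modules. Theorem \ref{thm:B} treats one rigid component at a time, and these functors involve several at once.
\item Extend Theorem \ref{thm:B} to positive characteristic. By Theorem \ref{thm:C}, the factor $L_C$ is unchanged there.
\end{enumerate}

\end{document}
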